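\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{{\bf R}}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Maximum modulus for Navier--Stokes equations]{A polynomial maximum modulus estimate for the stationary Navier--Stokes equations in plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A maximum modulus estimate with polynomial dependence on the Reynolds number is proved for the stationary Navier--Stokes equations in a bounded plane $C^2$ domain. The boundary velocity is only continuous, and its fluxes through the boundary components are arbitrary numbers with sum zero. The exponent depends only on the number of components. The estimate follows from a polynomial bound for the Dirichlet integral, which holds in every bounded Lipschitz domain and gives a quantitative solution of Leray's flux problem in the plane. The proof uses cut-off functions made from the stream function, the flux of vorticity through its level curves, and a doubling inequality for harmonic functions.
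\end{abstract}

\maketitle

\section{Introduction}

We show that the speed of a steady plane viscous flow exceeds the largest speed on the boundary by at most a fixed power of the Reynolds number.

For the stationary Stokes equations the viscosity plays no role. In a bounded $C^2$ domain $\Om$, every continuous boundary velocity $g$ with total flux zero is attained by exactly one Stokes flow $W\in C(\overline\Om)$, and
\begin{equation}\label{linear}
\max_{\overline\Om}|W|\le C(\Om)\max_{\pa\Om}|g| .
\end{equation}
We refer to Maremonti and Russo \cite{MRu}; in the plane the estimate goes back to the work of Miranda \cite{Mi} on biharmonic functions. Chang and Choe \cite{CC} found that for the nonstationary Stokes equations the normal component of $g$ is the obstruction to such an estimate. Chang, Choe and Kang \cite{CCK} extended this to the nonstationary Navier--Stokes equations.

The normal component is also the difficulty in the stationary nonlinear problem
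\begin{equation}\label{NS}
-\nu\De u+u\cdot\na u+\na p=0,\quad \dv u=0\quad\mbox{in }\Om,\qquad u=g\quad\mbox{on }\pa\Om .
\end{equation}
Let $\Ga_0,\dots,\Ga_m$ be the components of $\pa\Om$ and $N$ the outward unit normal. The compatibility condition is
\begin{equation}\label{compat}
\sum_{j=0}^m F_j=0,\qquad F_j=\int_{\Ga_j}g\cdot N\,d\ell .
\end{equation}
The known a priori bounds fall into three cases.

If $g$ is tangential, it can be extended into a layer whose width is of order $\nu$, and the bounds are polynomial in $1/\nu$; see for example Miranville and Wang \cite{MW}.

If $g$ is not tangential but every $F_j$ vanishes, solutions exist by the work of Leray \cite{L}. The explicit bounds come from the logarithmic cut-off of Hopf \cite{H} and are exponential in $1/\nu$. In three dimensions Solonnikov \cite{So} bounded $\max|u|$ by a function of $\max|g|$, and Maz'ya and Rossmann \cite{MRo} obtained, for domains of polyhedral type, the function $c_0te^{c_1t/\nu}$.

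If only \eqref{compat} holds, Hopf's method fails, as Takeshita \cite{T} showed. Existence in this case is Leray's problem. Amick \cite{A} solved it for symmetric plane flows, and Korobkov, Pileckas and Russo \cite{KPR} solved it for all plane $C^2$ domains. Their a priori bound comes from a compactness argument, and its dependence on the data is not specified.

As far as we know, no subexponential bound was available in the second case, and no explicit bound in the third case for general domains and large fluxes. We state our main theorem.

\begin{theo}\label{theorem1}
Let $\Om\subset\R^2$ be a bounded $C^2$ domain with $m+1$ boundary components, and let $g\in C(\pa\Om)$ satisfy \eqref{compat}. Then \eqref{NS} has a solution $u\in C(\overline\Om)\cap C^\infty(\Om)$, and every such solution satisfies
\begin{equation}\label{main}
\max_{\overline\Om}|u|\le C(\Om)\Big(1+\frac1\nu\max_{\pa\Om}|g|\Big)^{k}\max_{\pa\Om}|g| ,
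\end{equation}
where $k$ depends only on $m$. If every $F_j$ is zero, one can take $k=5$.
\end{theo}

Theorem \ref{theorem1} is deduced from a bound for the Dirichlet integral, in which the boundary data enter only through their Stokes flow. Put $\cV=\{v\in H^1_0(\Om):\dv v=0\}$. Let $W\in L^4(\Om)$ solve $-\De W+\na q=0$, $\dv W=0$ in $\Om$. We call $u$ a \emph{solution with the boundary values of $W$} if $v=u-W\in\cV$ and
\begin{equation}\label{weak}
\nu\int_\Om\na v:\na Y\,dx=\int_\Om u\otimes u:\na Y\,dx\qquad\mbox{for all }Y\in\cV .
\end{equation}
Here $a\otimes b:\na Y=a_ib_j\pa_jY_i$. Such a solution is smooth in $\Om$ and has a single-valued pressure.

\begin{theo}\label{theorem2}
Let $\Om\subset\R^2$ be a bounded Lipschitz domain with $m+1$ boundary components, and let $W\in L^4(\Om)$ be a Stokes flow. Then there is a solution with the boundary values of $W$, and every such solution satisfies
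$$
\|\na(u-W)\|_{L^2(\Om)}\le \frac{C(\Om)}{\nu}\Big(1+\frac1\nu\|W\|_{L^4(\Om)}\Big)^{k_0}\|W\|_{L^4(\Om)}^2 ,
$$
where $k_0$ depends only on $m$.
\end{theo}

For $g\in H^{1/2}(\pa\Om)$ the Stokes flow satisfies $\|W\|_{H^1}\le C\|g\|_{H^{1/2}}$, and \eqref{weak} defines the usual weak solutions. So we have the following form of Leray's a priori estimate.

\begin{coro}\label{coro}
In a bounded Lipschitz plane domain, \eqref{NS} has a weak solution for every $g\in H^{1/2}(\pa\Om)$ satisfying \eqref{compat}, and every weak solution satisfies
$$
\|u\|_{H^1(\Om)}\le C(\Om)\big(1+\nu^{-1}\|g\|_{H^{1/2}(\pa\Om)}\big)^{k_0+1}\|g\|_{H^{1/2}(\pa\Om)} .
$$
\end{coro}

Some power of the Reynolds number is necessary in Corollary \ref{coro}. In the annulus $1<r<2$, with $\nu=1$, the Hamel flow
$$
u=\frac Rr\,e_r+R\,\frac{r^{1+R}-r^{-1}}{2^{1+R}-2^{-1}}\,e_\theta
$$
has boundary data of size $R$, while $\|\na u\|_{L^2}$ is of order $R^{3/2}$. We do not know whether a positive power is necessary in \eqref{main}, and our exponents are surely far from optimal. We do not treat external forces or three-dimensional flows.

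The proof starts, as in \cite{L,A,KPR}, from the fact that a very large solution is almost a steady Euler flow vanishing on the boundary. We replace the distance to the boundary in Hopf's cut-off by the stream function of $u-W$. Such a cut-off is not seen by the main part of the convection term, and this settles the case of zero fluxes. For general fluxes we show that the vorticity has one sign in each annulus between streamlines that contains no part of the boundary. An energy identity then produces an almost irrotational region which surrounds a boundary component and in which the flow is not small. Quantitative unique continuation shows that no such region exists.

Several ideas come from earlier work. The balance of vorticity flux through a closed curve underlies the theorem of Prandtl and Batchelor \cite{B}. Korobkov, Pileckas and Russo \cite{KPR} integrate over level curves of the total head pressure and use the tree formed by the streamlines; we use level curves of the vorticity and a finite version of this tree. Test functions of the stream function are familiar in advection--diffusion at large P\'eclet number, see \cite{NPR}. The control of the growth of a harmonic function by its sign changes is due to Gelfond and Robertson \cite{R}, see also \cite{NPS}.

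\section{Stream function and vorticity flux}

Replacing $u$ by $u/\nu$, we assume $\nu=1$. The domain $\Om$ is bounded and Lipschitz, and $C,c$ denote positive constants depending only on $\Om$. The components $O_0,\dots,O_m$ of $\R^2\setminus\Om$ are called \emph{holes}, including the unbounded one $O_0$. Each hole contains a disc. We write $\de(x)=\dist(x,\pa\Om)$, $a^\perp=(-a_2,a_1)$ and $\na^\perp=(-\pa_2,\pa_1)$.

Let $u=W+v$ satisfy \eqref{weak} and set
$$
R=\|W\|_{L^4},\qquad J=\|\na v\|_{L^2}.
$$
Since $W$ is biharmonic,
\begin{equation}\label{interior}
|W|+\de|\na W|\le CR\,\de^{-1/2}\quad\mbox{in }\Om .
\end{equation}
The flux of $W$ through a Jordan curve in $\Om$ depends only on the holes it encloses, so it is at most $CR$ in modulus. The choice $Y=v$ in \eqref{weak} gives $J^2\le R(R+CJ)J$. Hence
\begin{equation}\label{small}
J\le 2R^2\qquad\mbox{if }R\le c .
\end{equation}

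For $J>0$ we normalize by
$$
\ep=1/J,\qquad V=\ep v,\qquad U=\ep u=V+\ep W,
$$
so that $\|\na V\|_{L^2}=1$ and
\begin{equation}\label{weakn}
\ep\int\na V:\na Y\,dx=\int U\otimes U:\na Y\,dx\qquad(Y\in\cV).
\end{equation}
Extend $V$ by zero. Then $V=\na^\perp\Psi$, where $\Psi\in H^2(\R^2)$ is smooth in $\Om$ and equals a constant $\Psi_j$ on $O_j$, with $\Psi_0=0$. We use two vorticities,
$$
\zeta=\curl V=\De\Psi,\qquad \om=\curl U=\zeta+\ep\curl W .
$$
By the Sobolev inequality,
\begin{equation}\label{sobolev}
\|\zeta\|_{L^2}=1,\qquad \|V\|_{L^{16}}\le C,\qquad |\Psi(x)-\Psi(y)|\le C|x-y|^{1/2}.
\end{equation}
A number different from all $\Psi_j$ which is a regular value of $\Psi$ in $\Om$ is called a \emph{regular level}. By Sard's theorem almost every number is one. Its level set consists of finitely many disjoint smooth Jordan curves in $\Om$, which we call \emph{streamlines}.

\begin{lemm}\label{levels}
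For every regular level $t$ and every Borel set $E\subset\R$,
$$
\int_{\{\Psi=t\}}|V|\,d\ell\le C,\qquad \int_{\{\Psi\in E\}}\big(|V|^2+|V|^4\big)\,dx\le C|E| .
$$
\end{lemm}

\begin{proof}
The first integral is the modulus of the integral of $\zeta$ over $\{\Psi>t\}$ if $t>0$, and over $\{\Psi<t\}$ if $t<0$. For the second, let $G(t)=\int_0^t1_E$, so that $|G|\le|E|$. For $q=0$ and $q=2$,
$$
\int_{\{\Psi\in E\}}|\na\Psi|^{q+2}dx=-\int G(\Psi)\dv\big(|\na\Psi|^q\na\Psi\big)\,dx\le C|E| .\qedhere
$$
\end{proof}

The next lemma is an energy identity for a region bounded by streamlines. The region may contain holes, and integrals over it are taken over its intersection with $\Om$.

\begin{lemm}\label{energy}
Let $S=\R^2$, or let $S$ be a plane domain bounded by finitely many streamlines, with outward normal $n$. Then
\begin{align*}
\int_S\zeta^2dx-\int_{\pa S}\zeta\,\pa_n\Psi\,d\ell
={}&-\int_S\zeta\,W\cdot\na\Psi\,dx+\ep\int_SW\otimes W:\na V\,dx\\
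&-\ep\int_{\pa S}(W\cdot V)(W\cdot n)\,d\ell .
\end{align*}
\end{lemm}

\begin{proof}
Let $h$ be smooth, equal to $1_S$ outside thin neighborhoods of the boundary curves, and a function of $\Psi$ in each of these neighborhoods. Then $V\cdot\na h=0$ and $Y=hV\in\cV$. We have
$$
\int\na V:\na Y=\int\zeta\curl Y=\int\big(h\zeta^2+\zeta\na h\cdot\na\Psi\big),
\qquad \int V\otimes V:\na Y=\int Y\cdot\na\frac{|V|^2}2=0 .
$$
Since $V\cdot\na V=\na|V|^2/2-\zeta\na\Psi$ and $\int W\cdot\na(h|V|^2)=0$,
$$
\int(V\otimes W+W\otimes V):\na Y=\int hW\cdot\Big(V\cdot\na V-\na\frac{|V|^2}{2}\Big)=-\int h\zeta\,W\cdot\na\Psi .
$$
Insert these into \eqref{weakn}, divide by $\ep$, and let the neighborhoods shrink to the curves.
\end{proof}

In $\Om$ the equations say that $\ep\na^\perp\om-\om U^\perp$ is the gradient of a single-valued function, namely $\ep^2(p+|u|^2/2)$. Taking the curl, we get
\begin{equation}\label{vort}
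\ep\De\om=U\cdot\na\om ,
\end{equation}
so $\om$ obeys the maximum and minimum principles. Integrating along any smooth Jordan curve $L\subset\Om$ with unit normal $n$, we get
\begin{equation}\label{flux}
\ep\int_L\pa_n\om\,d\ell=\int_L\om\,U\cdot n\,d\ell .
\end{equation}
Note that $\int_LU\cdot n\,d\ell=\ep\int_LW\cdot n\,d\ell$, because $\Psi$ is single-valued.

\section{Estimate for zero fluxes}

In this section we assume that $W$ is bounded and has zero flux through every Jordan curve in $\Om$. The following lemma gives the explicit exponent in Theorem \ref{theorem1}.

\begin{lemm}\label{zeroflux}
If $M\ge1$ and $|W|\le M$, then $J\le CM^5$.
\end{lemm}

\begin{proof}
We may assume $J\ge M$. Write $W=\na^\perp\Theta$ with $|\Theta|\le CM$. Interior estimates give $|\na W|\le CM/\de$. By Lemma \ref{energy} with $S=\R^2$,
\begin{equation}\label{z1}
1\le\Big|\int\zeta\,W\cdot\na\Psi\,dx\Big|+C\ep M^2 .
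\end{equation}
For $0<s<1$ let $b$ be a smooth function of $\Psi$ with values in $[0,1]$, which is $0$ where $\min_j|\Psi-\Psi_j|\le s$ and $1$ where $\min_j|\Psi-\Psi_j|\ge2s$. We take its first and second derivatives with respect to $\Psi$ bounded by $C/s$ and $C/s^2$. Then $b$ has compact support in $\Om$. Lemma \ref{levels} gives
\begin{equation}\label{z2}
\Big|\int(1-b)\zeta\,W\cdot\na\Psi\,dx\Big|\le CMs^{1/2},
\end{equation}
and also $\|\na b\|_{L^2}\le Cs^{-1/2}$ and $\|\na^2b\|_{L^2}\le Cs^{-3/2}$. By Hardy's inequality $\|b/\de\|_{L^2}\le Cs^{-1/2}$. Therefore $Y=\na^\perp(b\,\Theta)\in\cV$ satisfies $\|\na Y\|_{L^2}\le CMs^{-3/2}$.

Since $V\cdot\na b=0$, no derivative of $b$ appears in the main convection term:
$$
\int V\otimes V:\na Y=-\int\zeta\,V\cdot\na(b\,\Theta)=-\int b\,\zeta\,V\cdot\na\Theta=\int b\,\zeta\,W\cdot\na\Psi .
$$
By \eqref{weakn} and $\ep M\le1$, the left side is at most $C\ep M\|\na Y\|_{L^2}$ in modulus. With \eqref{z1} and \eqref{z2} this gives
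$$
1\le CMs^{1/2}+C\ep M^2s^{-3/2}.
$$
The choice $s=cM^{-2}$ yields $\ep\ge cM^{-5}$.
\end{proof}

\section{Maximum modulus estimate for arbitrary fluxes}

We return to a general Stokes flow $W\in L^4(\Om)$. Both theorems rest on the following lemma.

\begin{lemm}\label{key}
There are $k_0$ depending only on $m$, and $C_0$ depending only on $\Om$, such that $J\le(C_0+R)^{k_0}$.
\end{lemm}

We prepare three lemmas. In the first two we put
$$
s=\ep^{1/40}
$$
and assume that $s\le c$ is small and that $R\le1/s$. The first says that the vorticity is almost constant on most streamlines.

\begin{lemm}\label{good}
There is a set $\mathcal G$ of regular levels with $|\R\setminus\mathcal G|\le(2m+3)s$ such that the oscillation of $\om$ is at most $s$ on every streamline whose level is in $\mathcal G$. On these streamlines, and on every compact subset of $\Om$ bounded by them,
\begin{equation}\label{close}
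|\om-\zeta|\le s,\qquad |W|\le Cs^{-2}.
\end{equation}
\end{lemm}

\begin{proof}
Let $d=\min_j|\Psi-\Psi_j|$. Where $d\ge s/4$ we have $\de\ge cs^2$ by \eqref{sobolev}. The inequality $\de\ge cs^2$ passes from the boundary of a compact subset of $\Om$ to the whole subset. By \eqref{interior} it implies $|W|\le Cs^{-2}$ and $|\na W|\le Cs^{-4}$, and hence \eqref{close}.

Let $\chi_0$ be a cut-off function of $\Psi$ which is $0$ for $d\le s/4$ and $1$ for $d\ge s/2$, with derivative at most $C/s$. Put $\chi=\chi_0^2$. Multiply \eqref{vort} by $\chi^2\om$. Since $U\cdot\na\chi=\ep W\cdot\na\chi$, the factor $\ep$ cancels and we get
$$
\int|\na(\chi\om)|^2=\int\om^2|\na\chi|^2+\int\om^2\chi\,W\cdot\na\chi\le Cs^{-2}\int\chi\om^2|V|^2+Cs^{-4}.
$$
The last integral is at most $\|\chi\om\|_{L^4}\|\om\|_{L^2(\operatorname{supp}\chi)}\|V\|_{L^8}^2\le C\|\na(\chi\om)\|_{L^2}$. Hence
\begin{equation}\label{H1}
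\|\chi\om\|_{L^4}+\|\na(\chi\om)\|_{L^2}\le Cs^{-2}.
\end{equation}

Let $\chi_1$ be a similar function of $\Psi$, equal to $0$ for $d\le s/2$ and to $1$ for $d\ge s$. Put $w=\chi_1\om$. By \eqref{H1}, $\|\na w\|_{L^2}\le Cs^{-3}$. By \eqref{vort},
$$
V\cdot\na w=\ep\dv(\chi_1\na\om)-\ep(\na\chi_1+\chi_1W)\cdot\na\om .
$$
Both $\chi_1\na\om$ and $(\na\chi_1+\chi_1W)\cdot\na\om$ have $L^1$ norm at most $Cs^{-4}$. Let $\eta$ be a standard mollifier at scale $\ep^{1/2}$. Then $\|\eta*(V\cdot\na w)\|_{L^1}\le C\ep^{1/2}s^{-4}$. The commutator
$$
V\cdot\na(\eta*w)-\eta*(V\cdot\na w)=\int\eta(y)\big(V(x)-V(x-y)\big)\cdot\na w(x-y)\,dy
$$
has $L^1$ norm at most $C\ep^{1/2}\|\na V\|_{L^2}\|\na w\|_{L^2}$. So
$$
\|V\cdot\na(\eta*w)\|_{L^1}\le C\ep^{1/2}s^{-4}\le Cs^4 .
$$
The remainder $f=w-\eta*w$ satisfies $\|f\|_{L^2}\le C\ep^{1/2}s^{-3}$ and $\|\na f\|_{L^2}\le Cs^{-3}$. Hence $\|f\|_{L^4}\le C\ep^{1/4}s^{-3}$ and
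$$
\|V\cdot\na(f|f|)\|_{L^1}\le2\|V\|_{L^4}\|f\|_{L^4}\|\na f\|_{L^2}\le C\ep^{1/4}s^{-6}=Cs^4 .
$$
Let $\pa_\ell$ denote the derivative along a streamline. By the coarea formula,
$$
\int_{\R}\int_{\{\Psi=t\}}\big(|\pa_\ell(\eta*w)|+|\pa_\ell(f|f|)|\big)\,d\ell\,dt\le Cs^4 .
$$
Outside a set of levels of measure $s$, the inner integral is at most $Cs^3$. Since $|a-b|^2\le2\,\big|\,a|a|-b|b|\,\big|$, the oscillation of $w$ on each streamline of such a level is at most $Cs^{3/2}\le s$. Let $\mathcal G$ consist of those of these levels which are regular and at distance more than $s$ from every $\Psi_j$. On their streamlines $w=\om$.
\end{proof}

Levels in $\mathcal G$ and their streamlines are called \emph{good}. The \emph{type} of a Jordan curve in $\Om$ is the set of holes inside it. The curve is \emph{trivial} if this set is empty and \emph{essential} otherwise. Two disjoint essential curves of the same type are nested and bound an annulus contained in $\Om$.

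\begin{lemm}\label{annulus}
Let $A$ be the closed annulus between two good essential streamlines $L_0,L_1$ of the same type. Let $\om_i$ be the value of $\om$ at a point of $L_i$, and let $F$ be the flux of $W$ through $A$ from $L_0$ to $L_1$.

{\rm(a)} If $t$ is a regular value of $\om$ with $\om_0+s<t<\om_1-s$, then
$$
0<\int_{A\cap\{\om=t\}}|\na\om|\,d\ell=tF .
$$
The same holds with $\om,\om_0,\om_1$ replaced by their negatives.

{\rm(b)} There is $\sigma\in\{1,-1\}$ such that $\sigma\om\ge-2s$ in $A$.
\end{lemm}

\begin{proof}
In (a) we have $\om<t$ on $L_0$ and $\om>t$ on $L_1$. So the level set is a nonempty finite union of Jordan curves in the interior of $A$. Apply \eqref{flux} to each of them with $n=\na\om/|\na\om|$. By the divergence theorem in $A\cap\{\om>t\}$, the fluxes of $W$ through these curves add up to $F$. This proves (a), and the proof applies equally to $-\om$.

If one of $\om_0,\om_1$ were below $-s$ and the other above $s$, then (a) would apply with values $t$ of both signs, which is impossible. So $\sigma\om_i\ge-s$ for $i=0,1$ and some $\sigma$. Now (b) follows from the maximum principle.
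\end{proof}

The third lemma does not involve the flow. Its constant is independent of the shape of the domain.

\begin{lemm}\label{doubling}
Let $D$ be a domain on the Riemann sphere bounded by $n\ge1$ disjoint smooth Jordan curves in $\R^2$. Let $h$ be real and harmonic in $D$, continuous on $\overline D$, and constant on each boundary curve. If $\overline{B(x,32r)}\subset D$, then
$$
\sup_{B(x,2r)}|h|\le C_n\sup_{B(x,r)}|h| ,
$$
where $C_n$ depends only on $n$.
\end{lemm}

\begin{proof}
We may take $x=0$ and $r=1/4$. Let $M=\sup_{B(0,1/4)}|h|$. In polar coordinates $h=\sum_{l\in{\bf Z}} h_l\rho^{|l|}e^{il\theta}$ for $\rho\le8$, and $|h_l|\le4^{|l|}M$. Put $D'=D\setminus\overline{B(0,1)}$. Let $\tilde h$ be harmonic in $D'$, equal to $h$ on $\pa D$ and to $0$ on the unit circle. Let $\beta(\theta)=\sum\beta_le^{il\theta}$ be its radial derivative on the unit circle, which is real analytic.

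We have $h-\tilde h=\sum h_lH_l$ in $D'$, where $H_l$ is harmonic, equal to $e^{il\theta}$ on the unit circle and to $0$ on $\pa D$. The maximum principle gives $|H_l-\rho^{-|l|}e^{il\theta}|\le8^{-|l|}$ in $D'$. Hence $|h-\tilde h|\le6M$ on the circle $\rho=8$. The $l$-th Fourier coefficient of $\tilde h$ on this circle is $\gamma_l\beta_l$, where $\gamma_0=\log8$ and $\gamma_l=(8^{|l|}-8^{-|l|})/(2|l|)$ for $l\ne0$. So $|8^{|l|}h_l-\gamma_l\beta_l|\le6M$, and
\begin{equation}\label{modes}|\beta_l|\le C_nM\quad(|l|\le2n),\qquad |h_l|\le C\big(|\beta_l|+M\big)\quad(l\in{\bf Z}).
\end{equation}

We claim that $\beta$ has at most $2n$ sign changes. By the maximum principle, each component of $\{\tilde h\ne0\}$ reaches a curve of $\pa D$ on which $\tilde h\neq0$. It then contains a one-sided neighborhood of the whole curve. So there are at most $n$ components. Take points on the unit circle, in cyclic order, at which $\beta$ has alternating signs, and label each by the component adjacent to it. Consecutive labels differ. The pattern $a\dots b\dots a\dots b$ with $a\neq b$ is excluded by the Jordan curve theorem. A word in $n$ letters with these two properties has length at most $2n-1$: some letter occurs only once, and one deletes it and argues by induction. This proves the claim.

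Let $\alpha_1,\dots,\alpha_{2p}$, $p\le n$, be the points where $\beta$ changes sign. The function $\beta\prod_j\sin\frac{\theta-\alpha_j}2$ has one sign. So all its Fourier coefficients are bounded by the modulus of its mean, which is at most $C_nM$ by \eqref{modes}. It follows that the coefficients of $\beta\prod_j(e^{i\theta}-e^{i\alpha_j})$ are bounded by $C_nM$. We remove the factors one at a time. If $b=(e^{i\theta}-e^{i\alpha})b'$, then $b_l=b'_{l-1}-e^{i\alpha}b'_l$, and so
$$
|b'_l|\le|b'_0|+\sum_{|j|\le|l|}|b_j| .
$$
At each stage $|b'_0|\le C_nM$ by \eqref{modes}. We arrive at $|\beta_l|\le C_n(1+|l|)^{2n}M$. By \eqref{modes} the same bound holds for $h_l$, and $\sum|h_l|2^{-|l|}\le C_nM$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{key}.}

Let $K\ge3$ be an integer, to be chosen in Step 5 in terms of $m$. Put
$$
\lambda=C_0+R,\qquad k_0=40\,(12K)^{2^m+1},
$$
and suppose that $J>\lambda^{k_0}$. We obtain a contradiction when $C_0$ is large. In particular $s$ is small and $R\le1/s$, so Lemmas \ref{good} and \ref{annulus} apply.

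\medskip
\noindent\emph{Step 1. Rings.}
Fix a discrete set of good levels, called the grid, which meets every interval of length $Cs$. There are finitely many essential streamlines with level in the grid. For each type that occurs among them, we call the closed annulus between the innermost and the outermost one a \emph{ring}. A ring may reduce to a single curve.

There are at most $2^m$ rings, and they lie in $\Om$. An essential curve contained in a ring has the type of that ring. A streamline is either contained in a given ring or disjoint from it. It follows that the rings are pairwise disjoint.

We claim that there is a set $E\subset\R$ with $|E|\le Cs$ such that
\begin{equation}\label{E}
\begin{array}{c}
\mbox{every level outside $E$ is good, and each of its streamlines}\\
\mbox{is trivial or contained in a ring.}
\end{array}
\end{equation}
Let $L,L'$ be essential streamlines of the same type, disjoint from the rings, whose levels differ by more than $Cs$. A grid level lies strictly between their levels, and one of its streamlines separates $L$ from $L'$. That streamline has the same type. So the ring of this type exists and separates $L$ from $L'$. Therefore, for each type, the levels of the essential streamlines outside the rings lie in two intervals of length $Cs$. Let $E$ be the union of these intervals and of $\R\setminus\mathcal G$.

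Next put $\mu_i=\lambda^{-(12K)^i}$. One of the $2^m+1$ intervals $(\mu_{i+1},\mu_i)$, $0\le i\le2^m$, contains none of the numbers $\int_A|\zeta|$, where $A$ is a ring. For this $i$ we set
$$
\mu=\mu_i,\qquad \tau=\mu^K .
$$
Then $\mu_{i+1}=\tau^{12}$ and
\begin{equation}\label{param}
\mu\le1/C_0,\qquad R\le1/\mu,\qquad s\le\tau^{12}.
\end{equation}
Every ring is either \emph{active}, $\int_A|\zeta|\ge\mu$, or \emph{passive}, $\int_A|\zeta|\le\tau^{12}$. Below we use freely that $\mu$ is small.

\medskip
\noindent\emph{Step 2. Choice of a region.}
Let $A$ be an active ring with boundary curves $L_0,L_1$, and let $n$ point from $L_0$ toward $L_1$. Take $\sigma$ from Lemma \ref{annulus}(b). By \eqref{close}, $\sigma\zeta\ge-3s$ in $A$, so
$$
\sigma\int_{L_1}\pa_n\Psi\,d\ell-\sigma\int_{L_0}\pa_n\Psi\,d\ell=\sigma\int_A\zeta\,dx\ge\frac\mu2 .
$$
Exchanging $L_0$ and $L_1$ reverses $n$. So we can label the two curves in such a way that
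\begin{equation}\label{circ}
\sigma\int_{L_0}\pa_n\Psi\,d\ell\le-\frac\mu4 .
\end{equation}

Consider the graph whose vertices are the components of the complement of the active rings in $\R^2$, and whose edges are the active rings. By the Jordan curve theorem it is a finite tree. Direct each edge toward the component adjacent to $L_0$. A finite directed tree has a vertex with no outgoing edge. Let $S$ be this component. Then $\pa S$ consists of the curves $L_0$ of the adjacent active rings, and $n$ is the outward normal of $S$. There are at most $m+1$ such curves, since each component of $\R^2\setminus S$ contains a hole. If there is no active ring, then $S=\R^2$.

\medskip
\noindent\emph{Step 3. The vorticity is small in $S$ and on $\pa S$.}
We apply Lemma \ref{energy} to $S$. By \eqref{close} and Lemma \ref{levels}, the two terms containing $\ep$ are at most $C\ep s^{-4}\le s$.

We split $\int_S\zeta\,W\cdot\na\Psi$ into three parts. By H\"older's inequality, a passive ring $A$ contributes at most
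$$
\|W\|_{L^4}\|V\|_{L^8}\|\zeta\|_{L^1(A)}^{1/4}\|\zeta\|_{L^2}^{3/4}\le CR\tau^3 .
$$
By Lemma \ref{levels}, the set where $\Psi\in E$ contributes at most
$$
\|W\|_{L^4}\|\zeta\|_{L^2}\|V\|_{L^4(\{\Psi\in E\})}\le CRs^{1/4}\le CR\tau^3 .
$$
By \eqref{E}, the rest of $S\cap\Om$ is a union of good trivial streamlines $L$. On each of them the oscillation of $\zeta$ is at most $3s$, and the flux of $W$ is zero. So
$$
\Big|\int_L\zeta\,W\cdot\frac{\na\Psi}{|\na\Psi|}\,d\ell\Big|\le3s\int_L|W|\,d\ell .
$$
By the coarea formula, this part contributes at most $3s\int|W||V|\le CRs$.

On a boundary curve $L_0$ of $S$ we have $|\zeta-\om_0|\le2s$ and $\sigma\om_0\ge-2s$. Hence \eqref{circ} and Lemma \ref{levels} give
$$
-\int_{L_0}\zeta\,\pa_n\Psi\,d\ell\ge\frac\mu4|\om_0|-Cs .
$$
Altogether, using \eqref{param},
$$
\int_S\zeta^2dx+\frac\mu4\sum_{L_0\subset\pa S}|\om_0|\le\frac{C\tau^3}{\mu}\le\frac{\tau^2}4 .
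$$
Therefore
\begin{equation}\label{smallS}
\|\zeta\|_{L^2(S)}\le\tau,\qquad |\om_0|\le\tau\quad\mbox{for each curve $L_0$ of $\pa S$.}
\end{equation}
Since $\|\zeta\|_{L^2}=1$, we have $S\ne\R^2$. So $S$ has at least one boundary curve.

\medskip
\noindent\emph{Step 4. The vorticity stays small in a collar around $S$.}
Let $A$ be an active ring adjacent to $S$. In this step we assume $\sigma=1$. Otherwise the same argument applies to $-\Psi,-\zeta,-\om$, with the same flux $F$.

Since $A$ is active, $\max_A|\om|\ge c\mu$. By the maximum principle, \eqref{smallS} and $\om\ge-2s$, we get $\om_1\ge c\mu>10\tau$. Lemma \ref{annulus}(a) now shows that $F>0$. Thus $W$ has positive outward flux through every boundary curve of $S$. As $\dv W=0$ in $\Om$, it follows that
\begin{equation}\label{hole}
S\mbox{ contains a hole }O_j .
\end{equation}

Put $a=\mu^4$, and let $t_0$ be the level of $L_0$. Choose good levels
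$$
t_-\in(t_0-2a,t_0-a),\qquad t_+\in(t_0+a,t_0+2a),
$$
different from the level of $L_1$. The curve $L_1$ and the essential streamlines in $A$ of levels $t_\pm$ are nested. Let $L'$ be the one next to $L_0$, and let $A'$ be the closed annulus between $L_0$ and $L'$. The streamlines of levels $t_\pm$ in the interior of $A'$ are trivial. Let $I_1,\dots,I_q$ be the maximal ones among the closed discs that they bound. The set $A'\setminus\bigcup I_l$ is connected, contains $L_0$, and has no interior point of level $t_\pm$. So $t_-\le\Psi\le t_+$ on it.

Let $\om'$ be the value of $\om$ at a point of $L'$. We claim that $\om'\le5\tau$. Suppose not, and put
$$
\kappa=\min\big\{1,\ (\om-2\tau)_+/\tau\big\},\qquad Z=A'\cap\{2\tau<\om<3\tau\}.
$$
Then $\kappa=0$ on $L_0$ and $\kappa=1$ on $L'$. By the coarea formula and Lemma \ref{annulus}(a) for $A'$,
\begin{equation}\label{k1}
\int_{A'}|\na\kappa|^2dx=\tau^{-2}\int_{2\tau}^{3\tau}tF\,dt\le CR\le\frac C\mu .
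\end{equation}
Where $\kappa<1$ we have $|\zeta|\le4\tau$. So Green's formula and \eqref{circ} give
\begin{equation}\label{k2}
\int_{A'}\na\kappa\cdot\na\Psi\,dx=\int_{L_0}\pa_n\Psi\,d\ell+\int_{A'}(1-\kappa)\zeta\,dx\le-\frac\mu8 .
\end{equation}
By Lemma \ref{levels}, the integral of $|\na\Psi|^2$ over $A'\setminus\bigcup I_l$ is at most $Ca$. On a disc $I_l$ the oscillation of $\om$ is at most $s$, by the maximum principle. So if $I_l$ meets $Z$, then $|\zeta|\le4\tau$ on $I_l$. Since $\Psi$ is constant on $\pa I_l$, Poincar\'e's inequality then gives $\int_{I_l}|\na\Psi|^2\le C\tau^2|I_l|$. Hence
\begin{equation}\label{k3}
\int_Z|\na\Psi|^2dx\le C(a+\tau^2)\le C\mu^4 .
\end{equation}
Now $\na\kappa=0$ almost everywhere outside $Z$. So \eqref{k1}, \eqref{k2} and \eqref{k3} imply $\mu^2\le C\mu^3$, which is false. This proves the claim.

Since $\om_1>10\tau$, the claim shows that $L'\ne L_1$. Using the maximum principle once more, we conclude that
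\begin{equation}\label{collar}
|\zeta|\le6\tau\ \mbox{ in }A',\qquad\mbox{and the levels of $L_0$ and $L'$ differ by at least $a$.}
\end{equation}

\medskip
\noindent\emph{Step 5. Unique continuation.}
Let $D$ be the union of $S$ and the collars $A'\setminus L'$ of all adjacent active rings. We add the point $\infty$ if $O_0\subset S$. Then $D$ is a domain on the sphere bounded by at most $m+1$ streamlines, and $\|\zeta\|_{L^2(D)}\le C\tau$ by \eqref{smallS} and \eqref{collar}.

With $O_j$ as in \eqref{hole}, put $\varphi=\Psi-\Psi_j$. Let $h$ be the harmonic function in $D$ with the boundary values of $\varphi$. It is constant on each boundary curve. The complement of $D$ contains a hole, and hence one of $m+1$ fixed discs. So the Green function of $D$ is dominated by the Green function of the exterior of that disc, and its norm in $L^2(\Om)$ is bounded uniformly with respect to the pole. Since $\De\varphi=\zeta$, we obtain
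\begin{equation}\label{approx}
|h-\varphi|\le C\tau\quad\mbox{in }D .
\end{equation}
In particular $|h|\le C\tau$ on a fixed disc $B(x_0,r_0)\subset O_j$.

Let $\rho$ be the largest radius such that $|\varphi|\le a/4$ on $B(x_0,\rho)$. By \eqref{collar} we have $r_0\le\rho\le C$. There is a point $x_1$ with $|x_1-x_0|=\rho$ and $|\varphi(x_1)|=a/4$. By \eqref{sobolev}, $|\varphi|<a/2$ on the disc $B^*=B(x_0,\rho+ca^2)$. This disc lies in $D$. Otherwise it would meet both $L_0$ and $L'$ for some collar, contrary to \eqref{collar}.

We propagate the smallness of $h$ along the segment from $x_0$ to $x_1$. Let $y_0=x_0$, let $\varrho_i=\dist(y_i,\pa B^*)/64$, and let $y_{i+1}$ be obtained by moving the distance $\varrho_i$ from $y_i$ toward $x_1$. Then $\varrho_{i+1}=\frac{63}{64}\varrho_i$ and $B(y_{i+1},\varrho_{i+1})\subset B(y_i,2\varrho_i)$. The point $x_1$ lies in $B(y_i,2\varrho_i)$ for some $i\le64\log(C/a^2)$. A bounded number of applications of Lemma \ref{doubling} gives $|h|\le C\tau$ on $B(y_0,\varrho_0)$. One more application for each $i$ gives
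$$
|h(x_1)|\le Ca^{-b}\,\tau ,
$$
where $b\ge1$ depends only on $m$. By \eqref{approx}, $a/4\le Ca^{-b}\tau$, that is,
$$
\mu^{4+4b}\le C\mu^K .
$$
We fix $K\ge5+4b$, which depends only on $m$. Then $1\le C\mu\le C/C_0$, and this is false when $C_0$ is large.

\noindent$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{theorem2}.}

Lemma \ref{key} and \eqref{small} give, for every solution,
\begin{equation}\label{apriori}
J\le CR^2(1+R)^{k_0}.
\end{equation}
For $v\in\cV$ define ${\bf T}v\in\cV$ by
$$
\int\na{\bf T}v:\na Y\,dx=\int(W+v)\otimes(W+v):\na Y\,dx\qquad(Y\in\cV).
$$
The map ${\bf T}$ is continuous and compact, since $\cV$ is compactly embedded in $L^4$. If $v=t\,{\bf T}v$ with $0<t\le1$, then $t(W+v)$ is a solution with the boundary values of $tW$. Applying \eqref{apriori} to it, we get $\|\na v\|_{L^2}\le CR^2(1+R)^{k_0}$, uniformly in $t$. The Leray--Schauder theorem gives a fixed point of ${\bf T}$. This proves Theorem \ref{theorem2}, and Corollary \ref{coro} follows at once.

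\noindent$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{theorem1}.}

Let $M=\max|g|$, and let $W$ be the Stokes flow with boundary values $g$. By \eqref{linear}, $|W|\le CM$ and $R\le CM$. We use the $W^{1,4}$ estimate for the Stokes equations in a $C^2$ domain \cite[Theorem IV.6.1]{G}: if $v\in\cV$ and $\int\na v:\na Y=\int G:\na Y$ for all $Y\in\cV$, then $\|\na v\|_{L^4}\le C\|G\|_{L^4}$. For a solution $u=W+v$ it gives
\begin{equation}\label{W14}
\|\na v\|_{L^4}\le C\|u\|_{L^8}^2\le C(M+J)^2 .
\end{equation}
So $v$ is continuous on $\overline\Om$ and vanishes on $\pa\Om$, and the solution of Theorem \ref{theorem2} attains the boundary values $g$.

Conversely, let $u\in C(\overline\Om)\cap C^\infty(\Om)$ solve \eqref{NS}. Let $v\in\cV$ solve the linear problem with $G=u\otimes u$. Then $u-v$ is a Stokes flow in $C(\overline\Om)$ with boundary values $g$, and so $u-v=W$. Thus $u$ is a solution with the boundary values of $W$.

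By \eqref{W14} and \eqref{apriori},
$$
\max|u|\le CM+C(M+J)^2\le CM(1+M)^{2k_0+3}.
$$
This is \eqref{main} with $k=2k_0+3$. For $M\le1$ it gives $\max|u|\le CM$.

Finally let every $F_j$ be zero and $M\ge1$. Lemma \ref{zeroflux} gives $J\le CM^5$. By the Gagliardo--Nirenberg inequality and \eqref{W14},
$$
\max|v|\le C\|v\|_{L^{16}}^{4/5}\|\na v\|_{L^4}^{1/5}\le C(M+J)^{6/5}\le CM^6 .
$$
So \eqref{main} holds with $k=5$.

\noindent$\Box$

\end{document}
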